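\documentclass[a4paper,12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tP}{\widetilde{P}}
\newcommand{\tF}{\widetilde{F}}
\DeclareMathOperator{\diag}{diag}

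\begin{document}

\title{Recurrence and busy periods for critically loaded queueing networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study open generalized Jackson networks in which the largest station load is exactly one. The interarrival and service laws are general, subject to a moment of order greater than two, unbounded interarrival times, and a non-degenerate heavy-traffic covariance. We show that the network empties at arbitrarily large times if and only if $\alpha\ge0$, where $\alpha$ is an exponent of the associated driftless reflected Brownian motion. The emptying time has tail asymptotic to a multiple of $t^{-\alpha/2}$ if $\alpha>0$, and of $1/\log t$ if $\alpha=0$. The same holds for a class of multiclass priority networks. For two critical stations the criterion is a linear inequality in the variances. Popov recently proved that an exponential network is recurrent precisely when at most two stations are critical. For general laws, two critical stations can be transient, and any number can be recurrent.
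\end{abstract}

\noindent\emph{Key words:} Generalized Jackson network; critical load; recurrence classification; busy period; reflected Brownian motion; state-space collapse.

\medskip
\noindent\emph{AMS Subject Classification:} 60K25 (Primary) 60J25, 60J60, 90B15 (Secondary).

\tableofcontents

\section{Introduction}

\subsection{Overview}

Open queueing networks are a basic model for manufacturing and communication systems, and the first question about such a network is whether it keeps returning to the empty state. A \emph{generalized Jackson network} has single-server stations, renewal arrivals, i.i.d.\ service times and Markovian routing. Under standard regularity conditions it is positive recurrent if every station has load less than one, and its population grows linearly if some load exceeds one. In both cases the means of the interarrival and service times decide the outcome.

There remains the \emph{critical} case, where the largest load equals one. Here the fluid model has equilibria arbitrarily far from the origin, so it does not decide the question. For Poisson arrivals and exponential services, Popov~\cite{popov} has recently shown that the network is recurrent if and only if at most two stations have load one. His proof rests on the product-form invariant measure, which is not available for general laws.

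In this paper we settle the critical case for general laws, with any number of critical and subcritical stations. We give a necessary and sufficient condition for recurrence in terms of a single exponent $\alpha$, determined by the routing and the first two moments. The condition includes the borderline $\alpha=0$, where the exponential network with two critical stations lies. In the recurrent case we also find the tail asymptotics of the time to empty. The results extend to multiclass priority networks with state-space collapse and a Lipschitz reflection map, including feedforward networks and first-buffer-first-served re-entrant lines.

The general statement is in \S\ref{sec:results}. We begin with a special case that needs little notation.

\subsection{A motivating example: queues in series}

Jobs arrive in a renewal stream and visit single-server stations $1,\dots,d$ in order. Each station has i.i.d.\ service times, and all the sequences are independent. Suppose that the interarrival and service times are positive, have mean~$1$, and have a finite moment of some order greater than~$2$, and that the interarrival times are unbounded. Let $a$ be the interarrival variance and $s_j$ the service variance at station~$j$.

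Call the system \emph{recurrent} if it is a.s.\ empty at arbitrarily large times, and \emph{transient} if its population a.s.\ tends to infinity. A \emph{busy period} runs from an arrival to the empty system until the whole system is next empty. Write $\mathcal B$ for its length.

\begin{theorem}\label{thm:series}
\begin{enumerate}[label=(\roman*)]
\item Let $d=2$ and $s_1+s_2>0$. The system is recurrent if $s_1\le a$ and transient if $s_1>a$. In the recurrent case there is $c\in(0,\infty)$ such that, as $t\to\infty$,
\[
\Pr(\mathcal B>t)\sim\begin{cases}c\,t^{-\alpha/2}&\text{if }s_1<a,\\ c/\log t&\text{if }s_1=a,\end{cases}
\qquad
\alpha=\frac{\arctan(a/\kappa)-\arctan(s_1/\kappa)}{\pi/2-\arctan(s_1/\kappa)},
\]
where $\kappa:=(as_1+as_2+s_1s_2)^{1/2}$.
\item Let $d\ge2$. The system is transient if $s_1>a$. There is $c_d>0$ such that it is recurrent if $0<s_j\le c_d\,a$ for every $j$.
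\end{enumerate}
\end{theorem}

\begin{remark}
In (i) the second server affects the exponent, but has no effect on recurrence. With Poisson arrivals, a deterministic first server and an exponential second server, the tail is of order $t^{-1/4}$. Exchanging the two servers changes it to $1/\log t$.
\end{remark}

\subsection{Remarks on earlier work}

The stability of subcritical exponential networks is due to Jackson~\cite{jackson}. General laws were treated by Borovkov~\cite{borovkov}, Sigman~\cite{sigman}, Foss~\cite{foss} and Meyn \& Down~\cite{md}. The fluid method of Rybko \& Stolyar~\cite{rs} and Dai~\cite{dai95,dai96} gives criteria for stability and instability of multiclass networks; see~\cite{bramson08} for an account.

At critical load the closest work is that of Popov~\cite{popov}, who compares the capacities of an exponential network with those of its symmetrization. Some two-queue models are random walks in the quadrant. For these the zero-drift classification is due to Asymont, Fayolle \& Menshikov~\cite{afm}, and passage times are studied in~\cite{aim} and by da~Costa, Menshikov \& Wade~\cite{cmw}. Two parallel queues are treated by Peign\'e \& Woess~\cite{pw}. These results do not accommodate further stations, or the residual times in the state of a non-exponential network. We know of no earlier classification for generalized Jackson networks at critical load.

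Heavy-traffic theory approximates a critical network by a reflected Brownian motion: see Harrison \& Reiman~\cite{hr} and Reiman~\cite{reiman}, and, for multiclass networks, \cite{peterson,bramson98,williams98,bd}. Strong approximations appear in~\cite{horvath,cs,cy}. Their errors grow with time, so they do not directly show whether a fixed bounded set is visited. In two dimensions the limiting process was analysed by Varadhan \& Williams~\cite{vw}, and our $\alpha$ is then their exponent.

Our proof uses several known techniques. The construction of a homogeneous harmonic function by the Krein--Rutman theorem follows ideas of Bass \& Pardoux~\cite{bp} and of Kwon \& Williams~\cite{kw}, who treat smooth cones. The compactness argument for collapse is of the kind introduced by Bramson~\cite{bramson98}. Drift conditions over state-dependent times go back to Malyshev \& Menshikov~\cite{mm}. In~\cite{cmw}, powers of a Brownian harmonic function are applied to a time-compressed walk, so that its boundary behaviour averages out; we use this device with steps of unbounded length. Our one-dimensional test functions are of Lamperti's type~\cite{lamperti}.

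\section{Model and main results}\label{sec:results}

\subsection{Priority networks at critical load}

Vectors are columns, $|\cdot|$ is the $\ell^1$ norm, $e_k$ is a coordinate vector, and $\1=(1,\dots,1)^\top$.

There are finitely many single-server stations and $K$ classes of job. Each class is served at one station, and $\cC_j$ is the set of classes of station~$j$. Each station ranks its classes, and serves the oldest job of its highest non-empty class, with preemptive resume. Write $l\succeq k$ if $l$ and $k$ share a station and $l$ ranks at least as high as~$k$. A generalized Jackson network has one class per station.

Class $k$ has an external renewal stream of rate $\lambda_k$, with $\lambda_k=0$ if there is no stream. Its service times are i.i.d.\ with mean $m_k$. After service, a class-$k$ job joins class $l$ with probability $P_{kl}$ and otherwise leaves; $P$ has spectral radius less than~$1$. Interarrival and service times are strictly positive, and all times and routing decisions are independent. Set
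\[
F:=I-P^\top,\qquad \gamma:=F^{-1}\lambda,\qquad \rho_j:=\sum_{k\in\cC_j}\gamma_km_k .
\]
We take every $\gamma_k$ to be positive, and assume the following.
\begin{description}
\item[(C)] \emph{Critical load.} It holds that $\max_j\rho_j=1$.
\item[(M)] \emph{Moments.} All interarrival and service times have a finite moment of some order $p>2$.
\item[(U)] \emph{Unbounded interarrival times.} Each interarrival law has unbounded support.
\end{description}
Number the critical stations, those with $\rho_j=1$, as $1,\dots,d$. Number the classes so that, for $j\le d$, class $j$ is the lowest-ranked class of station~$j$.

The state $X_t$ consists of the queue lengths $Q(t)$, the residual interarrival times, and the residual service time of the oldest job in each class (zero for an empty class). It is a right-continuous strong Markov process~\cite{dai95}, with law $\Pr_x$ when started at~$x$. For a state $x$, let $z(x)\in\R_+^d$ be the vector of its first $d$ queue lengths. Let $y(x)$ be the sum of all its other coordinates, so that $|x|=|z(x)|+y(x)$. Put
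\[
Q^\circ(t):=(Q_k(t))_{k>d},\qquad \tau:=\inf\{t\ge0:Q(t)=0\}.
\]

Let $B_k(t)$ be the time spent serving class $k$ during $[0,t]$. Define the noise $\xi$ by
\begin{equation}\label{eq:balance}
Q(t)=Q(0)+\xi(t)+FN(t),\qquad N_k(t):=\gamma_kt-B_k(t)/m_k .
\end{equation}
The priority rule implies that, for every $k$,
\begin{equation}\label{eq:priority}
\begin{gathered}
B_k(t)\text{ and }t-\textstyle\sum_{l\succeq k}B_l(t)\text{ are non-decreasing,}\\
\text{and the latter is constant on any interval where }Q_k>0 .
\end{gathered}
\end{equation}
A \emph{fluid solution} is a continuous non-negative pair $(Q,B)$ with $B(0)=0$ that satisfies \eqref{eq:balance} and \eqref{eq:priority} with $\xi=0$.

The mean work that a class-$k$ job brings to critical station $j$ is
\[
A_{jk}:=\sum_{l\in\cC_j}m_l(F^{-1})_{lk}.
\]
Let $A_0$ be the square matrix formed by the first $d$ columns of $A$. When it is invertible, set $R:=A_0^{-1}$ and $H:=RA$. Given a c\`adl\`ag input $\zeta$ with $\zeta_0\in\R_+^d$, the \emph{Skorokhod problem} asks for a path $Z=\zeta+RY$ in $\R_+^d$, where $Y_0=0$ and each $Y_j$ is non-decreasing and increases only when $Z_j=0$.

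Let $a_k$ and $s_k$ be the squared coefficients of variation of the interarrival and service times of class $k$, and let $p_k:=P^\top e_k$. Define
\begin{equation}\label{eq:Gamma}
\Sigma:=\sum_k\lambda_ka_ke_ke_k^\top+\sum_k\gamma_k\bigl(\diag(p_k)-p_kp_k^\top+s_k(Fe_k)(Fe_k)^\top\bigr),\qquad\Gamma:=H\Sigma H^\top .
\end{equation}
The remaining hypotheses are these.
\begin{description}
\item[(S)] \emph{State-space collapse.} There is $t_0>0$ such that every fluid solution on $[0,t_0]$ with $|Q^\circ(0)|\le1$ has $Q^\circ(t_0)=0$.
\item[(L)] \emph{Lipschitz reflection.} The matrix $A_0$ is invertible, the Skorokhod problem is solvable for every input, and there is $C$ such that any two solutions satisfy $\sup_{t\le T}|Z_t-Z'_t|\le C\sup_{t\le T}|\zeta_t-\zeta'_t|$ for all $T$.
\item[($\Gamma$)] \emph{Non-degeneracy.} The matrix $\Gamma$ is positive definite.
\end{description}

\begin{remark}\label{rem:hyp}
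Hypotheses (S) and (L) hold for every generalized Jackson network (\S\ref{sec:gjn}) and every acyclic priority network (\S\ref{sec:acyclic}) that satisfies (C). For $k\in\cC_j$ with $j\le d$ we have $HFe_k=m_kRe_j$. Hence ($\Gamma$) holds whenever each critical station has a class with non-deterministic service.
\end{remark}

\subsection{Classification and emptying-time asymptotics}

For $\alpha\in[0,1]$ and $u\ge0$, write
\[
\omega(u):=(\mathrm e+u)^\alpha\ \text{ if }\alpha>0,\qquad \omega(u):=\log(\mathrm e+u)\ \text{ if }\alpha=0 .
\]

\begin{theorem}\label{thm:main}
Assume \textup{(C), (M), (U), (S), (L)} and \textup{($\Gamma$)}. Let $\alpha=\alpha(R,\Gamma)\le1$ be the exponent defined at \eqref{eq:alpha} below.
\begin{enumerate}[label=(\roman*)]
\item If $\alpha<0$, then $|z(X_t)|\to\infty$ a.s., from every initial state.
\item If $\alpha\ge0$, then from every initial state the network is a.s.\ empty at arbitrarily large times. There is $C<\infty$ such that
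\begin{equation}\label{eq:upper}
\Pr_x(\tau>t)\le C\,\omega(|x|)/\omega(\sqrt t)\quad\text{for all $x$ and all }t\ge0 .
\end{equation}
\item If $\alpha\ge0$, then the finite limit $U(x):=\lim_{t\to\infty}\omega(\sqrt t)\,\Pr_x(\tau>t)$ exists for every $x$. It is positive whenever $|z(x)|$ is large enough in terms of $y(x)$.
\item Suppose that $\alpha\ge0$, and that either there is only one arrival stream or all streams are Poisson. Then the length $\mathcal B$ of a busy period satisfies $\Pr(\mathcal B>t)\sim c/\omega(\sqrt t)$ for some $c\in(0,\infty)$.
\end{enumerate}
\end{theorem}

\begin{remarks}
(a) In every case $|z(X_t)|\to\infty$ in probability (Lemma~\ref{lem:regular}), so there is no stationary distribution. If the interarrival laws are also spread out, the sets $\{|x|\le r\}$ are petite~\cite{dai95,bramson08}. The proof then shows that $X$ is null Harris recurrent exactly when $\alpha\ge0$.

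(b) The theorem does not cover singular $\Gamma$, laws with only two moments, or non-Lipschitz reflection. For $d\ge3$ we obtain $\alpha$ from an eigenvalue problem and have no closed formula for it.
\end{remarks}

We now define $\alpha$. Let $W$ be a driftless Brownian motion with covariance $\Gamma$ and $W_0=0$. Under $\Pr_z$, let $Z$ solve the Skorokhod problem with input $z+W$. Let $\Sp:=\{z\in\R_+^d:|z|=1\}$. For $z\in\Sp$ and $b>1$, let $\pi_b(z)$ be the probability that $|Z|$ reaches $b$ before $1/b$. An \emph{annulus} is a set $\{z\in\R_+^d:b_1<|z|<b_2\}$ with $0<b_1<b_2<\infty$.

\begin{proposition}\label{prop:alpha}
Assume \textup{(L)} and \textup{($\Gamma$)}. The limit
\begin{equation}\label{eq:alpha}
\alpha:=\lim_{b\to\infty}\frac1{\log b}\log\frac{1-\pi_b(z)}{\pi_b(z)}
\end{equation}
exists in $(-\infty,1]$ and does not depend on $z\in\Sp$. Put $h(u):=u^\alpha/\alpha$ if $\alpha\ne0$ and $h(u):=\log u$ if $\alpha=0$. There is a function $g$ on $\R_+^d$ such that:
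\begin{enumerate}[label=(\roman*)]
\item $g$ is homogeneous of degree one, and $|z|\le g(z)\le C|z|$;
\item $g$ is locally H\"older away from $0$, with some exponent $\eta\in(0,1]$;
\item $h(g(Z))$, stopped when $Z$ leaves any given annulus, is a martingale.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:two}
Assume \textup{(L)} and \textup{($\Gamma$)}. If $d=1$, then $\alpha=1$. If $d=2$, put $\beta_1:=-R_{21}/R_{11}$ and $\beta_2:=-R_{12}/R_{22}$. Then $\alpha=(\theta_1+\theta_2)/\theta_0$, where
\[
\theta_0:=\frac\pi2+\arctan\frac{\Gamma_{12}}{\sqrt{\det\Gamma}},\qquad
\theta_j:=\arctan\frac{\Gamma_{12}+\beta_j\Gamma_{jj}}{\sqrt{\det\Gamma}}\quad(j=1,2).
\]
In particular, $\alpha$ has the sign of $\beta_1\Gamma_{11}+2\Gamma_{12}+\beta_2\Gamma_{22}$.
\end{proposition}

In a generalized Jackson network these quantities are routing probabilities. The entry $H_{jk}$ is the probability that $j$ is the first critical station on the route of a job starting at $k$, counting $k$ itself. For $i,j\le d$, let $\tP_{ij}$ be the probability that $j$ is the next critical station visited by a job leaving~$i$. When $d=2$, we have $\beta_1=\tP_{12}/(1-\tP_{11})$, the probability that a job at station~$1$ ever visits station~$2$, and symmetrically for~$\beta_2$.

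\begin{corollary}\label{cor:gjn}
Theorem~\ref{thm:main} applies to every generalized Jackson network satisfying \textup{(C), (M), (U)} and \textup{($\Gamma$)}. The exponent $\alpha$ does not depend on the service variances at subcritical stations. If $d=1$, the network is recurrent. If $d=2$, it is recurrent if and only if
\begin{equation}\label{eq:criterion}
\sum_k\lambda_k(a_k-1)\bigl(\beta_1H_{1k}^2+2H_{1k}H_{2k}+\beta_2H_{2k}^2\bigr)\ge(1-\beta_1\beta_2)\sum_{j=1}^2\gamma_j(s_j-1)\beta_j(1-\tP_{jj})^2 .
\end{equation}
\end{corollary}

Thus, with two critical stations, variable arrivals favour recurrence and variable services favour transience. For exponential laws both sides of \eqref{eq:criterion} vanish.

\subsection{Organization of the paper}

In \S\ref{sec:brownian} we construct $g$ and prove the estimates that we need for $Z$. In \S\ref{sec:approx} we couple the network to $Z$, with a polynomial error that is uniform in the initial state. Theorem~\ref{thm:main} is proved in \S\ref{sec:proofs}, and its applications in \S\ref{sec:examples}. The appendix states three results quoted from the literature. Constants $c,C\in(0,\infty)$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on the network and may change from line to line.

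\section{The Brownian exponent}\label{sec:brownian}

\subsection{Regularity}

Throughout this section we assume (L) and ($\Gamma$). By (L), $Z$ is a continuous Feller process with Brownian scaling. A continuous path $f$ in $\R_+^d$ solves the Skorokhod problem with input $f$. So, if $f(0)=z$, then under $\Pr_z$,
\begin{equation}\label{eq:tube}
\sup_{t\le T}|Z_t-f(t)|\le C\sup_{t\le T}|z+W_t-f(t)| .
\end{equation}
By ($\Gamma$), $Z$ therefore stays in any given tube around $f$ with positive probability.

Let $\ell(z):=\1^\top A_0z$. Since $A_0$ is non-negative with positive diagonal, $\ell(z)\asymp|z|$ on $\R_+^d$. Also
\begin{equation}\label{eq:ell}
\ell(Z_t)=\ell(z)+\ell(W_t)+|Y_t| .
\end{equation}
Hence $\ell(Z_T)\ge\sup_{t\le T}\ell(W_T-W_t)$, and the reflection principle gives
\begin{equation}\label{eq:anti}
\Pr_z\bigl(|Z_T|\le\theta\sqrt T\bigr)\le C\theta\quad\text{for all }z\in\R_+^d\text{ and }\theta,T>0 .
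\end{equation}
By the Markov property, the exit time from $\{|z|<b\}$ has mean at most $Cb^2$.

\begin{lemma}\label{lem:minor}
Let $L:=4d+3$. If $z,z'\in\R_+^d$, $u>0$ and $|z-z'|\le u$, then
\[
\Pr_{z'}\Bigl(Z_{u^2}\in\mathrm dw,\ \sup_{t\le u^2}|Z_t-z|<Lu\Bigr)\ge cu^{-d}\ud w\quad\text{on }\{w:|w-z-4u\1|\le u\}.
\]
\end{lemma}

\begin{proof}
By scaling take $u=1$. By \eqref{eq:tube}, with probability at least $c$ we have $|Z_t-z'-8t\1|<1$ for all $t\le1/2$. Then $Z_{1/2}$ is within distance $2$ of $z+4\1$. The open ball of radius $3$ about this point lies in the interior of the orthant, so $Z$ moves there as a free Brownian motion. The transition density at time $1/2$ of this motion, killed on leaving the ball, is bounded below on compact subsets.
\end{proof}

Let $\sigma$ be the exit time from an annulus $O$, let $\phi$ be bounded and measurable, and put $v(z):=\E_z\phi(Z_\sigma)$. Suppose that the closed ball of radius $Lu$ about $z$, taken in $\R_+^d$, lies in $O$. Stop the martingale $v(Z)$ at time $u^2$ or on reaching distance $Lu$ from $z$. By Lemma~\ref{lem:minor}, for starting points within distance $u$ of $z$, the laws of the stopped position dominate a common measure of mass $c$. So the oscillation of $v$ on the ball of radius $u$ is at most $1-c$ times its oscillation on the ball of radius $Lu$. Iterating, we find $\eta\in(0,1]$ such that, on each compact $O'\subset O$,
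\begin{equation}\label{eq:holder}
|v(z)-v(z')|\le C_{O,O'}\|\phi\|_\infty|z-z'|^\eta .
\end{equation}

\subsection{A homogeneous harmonic function}

\begin{proof}[Proof of Proposition~\ref{prop:alpha}]
We first construct a number $\alpha$ and a function $g$ satisfying (i)--(iii), and then verify \eqref{eq:alpha}.

Let $O_n$ be the annulus $2^{n-1}<|z|<2^{n+1}$, with exit time $\sigma^n$. For $\phi\in C(\Sp)$ and $z\in\Sp$, define
\[
\cK_\pm\phi(z):=\E_z\bigl[\phi(Z_{\sigma^0}/|Z_{\sigma^0}|);\ |Z_{\sigma^0}|=2^{\pm1}\bigr],\qquad \cK(\theta):=2^\theta\cK_++2^{-\theta}\cK_- .
\]
By \eqref{eq:holder}, $\cK_\pm$ are compact operators on $C(\Sp)$. They send non-zero non-negative functions to strictly positive ones: apply \eqref{eq:tube} to a path that moves within $\Sp$ to a point where $\phi>0$, and then radially out of the closure of $O_0$.

By Theorem~\ref{thm:kr}, $\cK(\theta)$ has a principal eigenvalue $\Lambda(\theta)$ with a strictly positive eigenfunction $\phi_\theta$, which we normalize to equal $1$ at a fixed point. Both are differentiable in $\theta$. We have $\Lambda(0)=1$ and $\phi_0\equiv1$, while $\Lambda(\theta)\ge\min\cK(\theta)1\ge c\,2^{|\theta|}$.

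If $\Lambda'(0)\ne0$, there is therefore $\alpha\ne0$ with $\Lambda(\alpha)=1$. In this case put $\Phi(z):=|z|^\alpha\phi_\alpha(z/|z|)$ on $\bigcup_{n\in\mathbb Z}2^n\Sp$. If $\Lambda'(0)=0$, differentiating the eigenvalue equation at $0$ gives
\[
\cK(0)\dot\phi_0+(\log2)(\cK_+1-\cK_-1)=\dot\phi_0,
\]
where the dot denotes the derivative in $\theta$. In this case put $\alpha:=0$ and $\Phi(z):=\log|z|+\dot\phi_0(z/|z|)$ on the same set. In both cases, scaling gives
\[
\Phi(z)=\E_z\Phi(Z_{\sigma^n})\quad\text{for }z\in2^n\Sp .
\]
Use this formula to define $\Phi$ on all of $O_n$. The definitions agree on $O_n\cap O_{n+1}$, since by the strong Markov property both give the mean of $\Phi$ at the exit from that intersection. The function $\Phi$ is locally H\"older by \eqref{eq:holder}. Stopping successively at the levels $2^n$ shows that $\Phi(Z)$ is a martingale until the exit from any annulus. By scaling, so is $\Phi(uZ)$ for each $u>0$.

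Now $\Phi(2z)=2^\alpha\Phi(z)>0$ if $\alpha\ne0$, and $\Phi(2z)=\Phi(z)+\log2$ if $\alpha=0$. Set $g(0):=0$ and, in the two cases respectively,
\[
g(z)^\alpha:=\frac1{\log2}\int_1^2u^{-\alpha}\Phi(uz)\frac{\mathrm du}u,\qquad
\log g(z):=\frac1{\log2}\int_1^2\bigl(\Phi(uz)-\log u\bigr)\frac{\mathrm du}u .
\]
The integrands are invariant under $u\mapsto2u$, so $g$ is homogeneous of degree one. After multiplying $g$ by a constant, (i)--(iii) hold.

Finally, take any pair $(\alpha,g)$ satisfying (i)--(iii), and stop $h(g(Z))$ when $|Z|$ reaches $b$ or $1/b$. As $b\to\infty$, optional stopping gives $\pi_b(z)\asymp b^{-\alpha}$ if $\alpha>0$, $\pi_b(z)\to1/2$ if $\alpha=0$, and $1-\pi_b(z)\asymp b^\alpha$ if $\alpha<0$. This proves \eqref{eq:alpha}. By \eqref{eq:ell}, $\ell(Z)$ is a submartingale, so $\pi_b(z)\ge c/b$ for large $b$. Hence $\alpha\le1$.
\end{proof}

For functions on $(0,\infty)$, define the Bessel operator
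\[
\cL f(u):=f''(u)+(1-\alpha)f'(u)/u .
\]

\begin{lemma}\label{lem:bessel}
There is $c_1>0$ with the following property. Let $r:=g(z)>0$ and $0<T\le c_1r^2$, and let $\sigma$ be the exit time of $g(Z)$ from $(r/2,2r)$. Then $\Pr_z(\sigma\le T)\le C\exp(-cr^2/T)$. If $f$ is $C^2$ and $\cL f\ge\mu\ge0$ on $[r/2,2r]$, then
\[
\E_zf(g(Z_{T\wedge\sigma}))\ge f(r)+c\mu T .
\]
\end{lemma}

\begin{proof}
By continuity and homogeneity, $g\in(r/2,2r)$ within distance $cr$ of $z$. The first claim follows from \eqref{eq:tube} with the constant path. For $v\in[r/2,2r]$,
\[
f(v)-f(r)-r^{1-\alpha}f'(r)\bigl(h(v)-h(r)\bigr)=\int_r^vu^{\alpha-1}\int_r^uw^{1-\alpha}\cL f(w)\ud w\ud u\ge c\mu(v-r)^2 .
\]
Since $h(g(Z_{t\wedge\sigma}))$ is a martingale, it suffices to show that $\E_z(g(Z_{T\wedge\sigma})-r)^2\ge cT$.

Put $u:=\sqrt T$, and let $J$ and $J'$ be the balls of radii $u$ and $u/2$ about $z+4u\1$. For small $c_1$, the event in Lemma~\ref{lem:minor} implies $\sigma>T$. So the expectation is at least $cu^{-d}\int_J(g(w)-r)^2\ud w$. Dilation by the factor $\kappa:=1+u/(4r)$ maps $J'$ into $J$, and $g(\kappa w)-g(w)\ge u/8$ on $J'$. Hence
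\[
(g(w)-r)^2+(g(\kappa w)-r)^2\ge cu^2\quad\text{for }w\in J' .
\]
Integrating over $J'$ completes the proof.
\end{proof}

\subsection{Hitting the origin}

Let $\tau_Z:=\inf\{t\ge0:Z_t=0\}$. The next lemma is needed only for parts (iii) and (iv) of Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:survival}
If $\alpha\ge0$, there is $c_*\in(0,\infty)$ such that $g(z)^{-\alpha}\Pr_z(\tau_Z>1)\to c_*$ as $z\to0$.
\end{lemma}

\begin{proof}
If $\alpha=0$, optional stopping shows that $\tau_Z=\infty$ a.s.\ for $z\ne0$, so $c_*=1$. Let $\alpha>0$, and put $\varsigma_b:=\inf\{t:g(Z_t)\ge b\}$. Optional stopping now gives
\begin{equation}\label{eq:ruin}
\Pr_z(\varsigma_b<\tau_Z)=(g(z)/b)^\alpha\quad\text{for }0<g(z)\le b .
\end{equation}
Splitting the path at the levels $b2^{-n}$ and using the exit-time bound after \eqref{eq:anti}, we get
\begin{equation}\label{eq:Ztime}
\E_z[\varsigma_b\wedge\tau_Z]\le C\sum_{n\ge0}(2^ng(z)/b)^\alpha(b2^{-n})^2\le Cg(z)^\alpha b^{2-\alpha}.
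\end{equation}

Fix $\kappa>\sup_{|z|\le L}g(z)$. On $\{g=1\}$, consider the kernel $\Pr_w(Z_{\varsigma_\kappa}/\kappa\in\cdot\mid\varsigma_\kappa<\tau_Z)$. It satisfies Doeblin's condition. Indeed, $c\le|w|\le1$, so the proof of Lemma~\ref{lem:minor} applies with $z=0$, $z'=w$, $u=1$ and a tube narrow enough to exclude the origin. Let $\chi$ be its invariant law.

The probability in \eqref{eq:ruin} depends only on $g(z)$. So, given $\varsigma_b<\tau_Z$, the rescaled positions at the successive levels $b\kappa^{-n}\ge g(z)$ form a Markov chain with this kernel. Hence the conditional law of $Z_{\varsigma_b}/b$ tends to $\chi$ in total variation as $z\to0$.

Let $c_-$ and $c_+$ be the lower and upper limits in the statement, and put
\[
c(b):=b^{-\alpha}\int\Pr_{bw}(\tau_Z>1)\,\chi(\mathrm dw)\in(0,\infty).
\]
The strong Markov property at $\varsigma_b$ gives $c_-\ge c(b)$. For $\theta>0$, split the event $\tau_Z>1+\theta$ according to whether $\varsigma_b\wedge\tau_Z>\theta$. Scaling and \eqref{eq:Ztime} give
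\[
(1+\theta)^{-\alpha/2}c_+\le c(b)+Cb^{2-\alpha}/\theta\le c_-+Cb^{2-\alpha}/\theta .
\]
In particular $c_+<\infty$. Let $b\to0$ and then $\theta\to0$.
\end{proof}

\section{Approximation of the network}\label{sec:approx}

In this section and the next, we assume the hypotheses of Theorem~\ref{thm:main}.

\subsection{Pathwise collapse}

\begin{lemma}\label{lem:collapse}
There is $c_0>0$ such that the following holds on every sample path, for all $s\ge0$ and $b>0$. If $|Q^\circ(s)|\le b$ and $|\xi(t)-\xi(s)|\le c_0b$ for $t\in[s,s+t_0b]$, then $|Q^\circ(s+t_0b)|\le b/2$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $c_0\to0$, and consider the paths
\[
b^{-1}\bigl(Q(s+bt),\,B(s+bt)-B(s)\bigr),\qquad t\in[0,t_0].
\]
They satisfy \eqref{eq:balance} and \eqref{eq:priority}, with noise tending uniformly to zero. Their queue coordinates change by at most a constant $C'$. If one of the first $d$ coordinates starts above $C'+1$, subtract a constant from it so that it starts at $C'+1$. It stays positive, so \eqref{eq:balance} and \eqref{eq:priority} still hold.

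The initial values are now bounded, and the busy times are $1$-Lipschitz. So a subsequence converges uniformly. The limit is a fluid solution, because near a time at which its $k$th queue is positive, the approximating queues are eventually positive too. It has $|Q^\circ(0)|\le1$ and $|Q^\circ(t_0)|\ge1/2$, contrary to (S).
\end{proof}

Say that $\xi$ is \emph{$b$-flat} on $[s,T]$ if $|\xi(t)-\xi(t')|\le c_0b$ whenever $t,t'\in[s,T]$ and $|t-t'|\le t_0b$. Iterate the lemma, and use the Lipschitz continuity of $N$ within each interval of length $t_0b$. This gives
\begin{equation}\label{eq:flat}
|Q^\circ(s)|\le b\text{ and $\xi$ is $b$-flat on }[s,T]\quad\Longrightarrow\quad\sup_{s\le t\le T}|Q^\circ(t)|\le Cb .
\end{equation}

For $j\le d$ we have $(AFN(t))_j=t-\sum_{k\in\cC_j}B_k(t)$. This is the idle time of station $j$, and it increases only when $Q_j=0$. Write $H=(I,H^\circ)$ in block form and multiply \eqref{eq:balance} by $H$. We see that $z(X_t)$ solves the Skorokhod problem with input
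\begin{equation}\label{eq:input}
z(X_0)+H\xi(t)+H^\circ\bigl(Q^\circ(0)-Q^\circ(t)\bigr).
\end{equation}
Now bound $Q^\circ$ by \eqref{eq:flat}, then $z(X_t)$ by (L), and then $N$ by \eqref{eq:balance}. The result is
\begin{equation}\label{eq:pathwise}
\sup_{t\le T}\bigl(|Q(t)|+|N(t)|\bigr)\le C\Bigl(|Q(0)|+\sup_{t\le T}|\xi(t)|\Bigr).
\end{equation}

\subsection{Coupling with reflected Brownian motion}

\begin{proposition}\label{prop:coupling}
For all states $x$ and all $T\ge1$,
\begin{equation}\label{eq:moment}
\E_x\sup_{t\le T}|X_t|^2\le C(|x|^2+T).
\end{equation}
Moreover, there is $\eps\in(0,1/24]$ such that the following holds for all large $T$ and all $x$ with $|x|\le T^{2/3}$. The process $X$ started at $x$ can be coupled with $Z$ started at $z(x)$ so that, with probability at least $1-CT^{-\eps}$,
\begin{equation}\label{eq:coupling}
\sup_{t\le T}\bigl(|z(X_t)-Z_t|+y(X_t)\bigr)\le Cy(x)+T^{1/2-\eps}\quad\text{and}\quad y(X_T)\le T^{1/2-\eps}.
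\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the noise.} Regard each arrival stream, and the service process of each class, as a clock. Clock $i$ has i.i.d.\ durations $v_i(n)$ with mean $\bar v_i$. Its $n$th ring adds a vector $w_i(n)$ to $Q$; these vectors are i.i.d.\ and bounded, with mean $\bar w_i$. For the stream of class $k$, $\bar w_i=e_k$. For the service of class $k$, $\bar w_i=-Fe_k$.

Let $r_i\le y(x)$ be the initial residual time of the clock. If $r_i>0$, it replaces the first duration $v_i(1)$. By time $t$ the clock has run for time $B_i(t)$ and has rung $D_i(t)$ times; for a stream, $B_i(t)=t$. Its nominal rate $\gamma_i$ is $\lambda_k$ or $\gamma_k$, respectively. Define
\[
S_i(n):=\sum_{l\le n}\Bigl(w_i(l)-\frac{\bar w_i}{\bar v_i}v_i(l)\Bigr),\qquad
\psi(t):=\sum_i\frac{\bar w_i}{\bar v_i}\bigl(B_i(t)\wedge r_i\bigr).
\]
Let $n_i:=\min\{n\ge2:v_i(2)+\dots+v_i(n)>T\}$ and $v^*:=\max_i\max_{n\le n_i}v_i(n)$. Then $n_i>D_i(T)$, and for $t\le T$,
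\begin{equation}\label{eq:clock}
\Bigl|B_i(t)-\sum_{n\le D_i(t)}v_i(n)-\bigl(B_i(t)\wedge r_i\bigr)\Bigr|\le2v^* .
\end{equation}
Since $FN(t)=\sum_i\bar w_iB_i(t)/\bar v_i$, it follows that
\begin{equation}\label{eq:noise}
\xi(t)=\sum_iS_i(D_i(t))-\psi(t)+O(v^*),\qquad|\psi(t)|\le Cy(x).
\end{equation}
The residual time of clock $i$ at $t\le T$ is at most $r_i+v^*$, and it is at most $v^*$ once $B_i(t)\ge r_i$.

Each $n_i$ is a stopping time with $\E n_i\le CT$. Doob's inequality and Wald's identities give $\E\max_{n\le n_i}|S_i(n)|^2\le CT$ and $\E(v^*)^2\le CT$. With \eqref{eq:pathwise} and \eqref{eq:noise}, this proves \eqref{eq:moment}.

\emph{Step 2: Gaussian approximation.} Let $n_T:=\lceil2T\max_i\bar v_i^{-1}\rceil$. By Theorem~\ref{thm:einmahl}, we may couple the clocks, independently of each other, with Brownian motions $W_i$ having the covariances of the walks $S_i$. For sufficiently small $\eps\le1/24$, the following then hold for all $i$, with probability at least $1-CT^{-\eps}$:
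\begin{gather*}
\max_{n\le n_T}|S_i(n)-W_i(n)|\le T^{1/2-3\eps},\qquad\max_{n\le n_T}v_i(n)\le T^{1/2-3\eps},\\
\max_{n\le n_T}\Bigl|\sum_{l\le n}(v_i(l)-\bar v_i)\Bigr|\le T^{2/3},\qquad
\sup_{u,u'\le n_T}\frac{|W_i(u)-W_i(u')|}{(1+|u-u'|)^{1/2}}\le T^\eps .
\end{gather*}
The last three bounds follow from (M), Kolmogorov's inequality and Gaussian tail estimates. We work on this event, with $T$ large.

On it, $n_i\le n_T$. By \eqref{eq:noise} and \eqref{eq:pathwise}, both $\xi$ and $N$ are $O(T^{2/3})$ on $[0,T]$. Then \eqref{eq:clock} gives $D_i(t)=\gamma_it+O(T^{2/3})$. The process $\widehat W_t:=\sum_iW_i(\gamma_it)$ is a Brownian motion with covariance $\Sigma$. Since $1/3+\eps\le1/2-3\eps$, we obtain
\begin{equation}\label{eq:gauss}
\xi(t)=\widehat W_t-\psi(t)+O(T^{1/2-3\eps}),\qquad t\le T .
\end{equation}
Also $B_i(T/2)\ge cT\ge r_i$ for every $i$, so $\psi$ is constant on $[T/2,T]$.

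\emph{Step 3: collapse.} Put $b_*:=T^{1/2-2\eps}$. For $b\ge b_*$, the increments of $\xi+\psi$ over intervals of length at most $t_0b$ are bounded by $CT^\eps\sqrt b+CT^{1/2-3\eps}\le c_0b/2$. So $\xi$ is $b$-flat on $[0,T]$ for $b=b_*+Cy(x)$. By \eqref{eq:flat},
\[
\sup_{t\le T}|Q^\circ(t)|\le b_0:=C(b_*+y(x)).
\]
Let $Z$ solve the Skorokhod problem with input $z(x)+H\widehat W$. Compare this input with \eqref{eq:input}, and use \eqref{eq:gauss}, (L) and the bound on the residual times. This gives the first part of \eqref{eq:coupling}.

On $[T/2,T]$, the noise is $b$-flat for every $b\ge b_*$. Starting at time $T/2$, apply Lemma~\ref{lem:collapse} with $b=b_0,b_0/2,\dots$ for as long as $b\ge b_*$. This brings $|Q^\circ|$ below $b_*$ within time $2t_0b_0<T/2$. By \eqref{eq:flat}, $|Q^\circ(T)|\le Cb_*$. The residual times at $T$ are at most $v^*$, and the second part of \eqref{eq:coupling} follows.
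\end{proof}

\subsection{Regular states}

Call a state $x$ \emph{regular} if $|z(x)|\ge2$ and $y(x)\le|z(x)|^{1-\eps}$.

\begin{lemma}\label{lem:regular}
For all large $T$, all $x$ with $|x|\le T^{3/5}$, and all $\theta\ge T^{-\eps/2}$,
\[
\Pr_x\bigl(X_T\text{ is regular and }|z(X_T)|\ge\theta\sqrt T\bigr)\ge1-C\theta .
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:coupling} and Chebyshev's inequality, with probability at least $1-CT^{-\eps}$ we have $y(X_{T/2})\le T^{1/2-\eps}$ and $|X_{T/2}|\le(T/2)^{2/3}$. Apply the coupling again from time $T/2$, and use \eqref{eq:anti}. With probability at least $1-C\theta$, we get $y(X_T)\le T^{1/2-\eps}$ and
\[
|z(X_T)|\ge2\theta\sqrt T-CT^{1/2-\eps}\ge\theta\sqrt T\ge T^{(1-\eps)/2}.
\]
Such a state is regular, because $(1-\eps)^2/2\ge1/2-\eps$.
\end{proof}

Let $\sigma_b:=\inf\{t\ge0:|X_t|\ge b\}$. Apply the lemma repeatedly with a small fixed $\theta$ and $T=b^2/\theta^2$. This gives
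\begin{equation}\label{eq:exit}
\E_x\sigma_b\le Cb^2\quad\text{for all $x$ and all }b\ge1 .
\end{equation}

\section{Tails of emptying times}\label{sec:proofs}

\subsection{Outline of the proofs}

From a state of size $r$, we observe the network again after a time of order $r^{2-\delta}$. This is long enough for the coupling error to be negligible. It is also short enough that $Z$ stays at scale $r$, where $h(g(Z))$ is a martingale. We perturb $h'$ by a factor $1\pm u^{-\delta}$. The resulting drift has a definite sign and dominates the coupling error. For $\alpha\ge0$ the perturbed functions remain asymptotic to $h$, which allows us to decide the case $\alpha=0$ and to obtain limits.

A long interarrival time can take the network from a large state to the empty one, so failures of the coupling need care. For lower bounds we discard the path at its first failure. For upper bounds we give irregular states a larger value of the Lyapunov function.

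\subsection{Time compression and Lyapunov function increments}

Set $\delta:=\eps\eta/16$ and $T(x):=|x|^{2-\delta}$, and abbreviate $g(x):=g(z(x))$. For regular states, $g(x)\asymp|x|$ and $g(x)\ge2$. Under $\Pr_x$, write $T=T(x)$ and $X^*:=\sup_{t\le T}|X_t|$. For regular $x$ with $g(x)=r$, define the good event
\[
G:=\{X_T\text{ is regular}\}\cap\{r/3\le g(X_t)\le3r\text{ and }y(X_t)\le r\text{ for all }t\le T\}.
\]
On $G$ the network does not empty during $[0,T]$, and $X^*\le C|x|$. For irregular $x$, put $G:=\emptyset$. By Lemma~\ref{lem:regular}, for every $x$ with $|x|$ large,
\begin{equation}\label{eq:irregular}
\Pr_x(X_T\text{ is irregular})\le C|x|^{-8\delta}.
\end{equation}

\begin{lemma}\label{lem:step}
Let $x$ be regular with $r:=g(x)$ large. Then $\Pr_x(G^c)\le Cr^{-8\delta}$. Suppose that $f$ is $C^2$, with $\cL f\ge\mu\ge0$ and $|f|+r|f'|\le M$ on $[r/3,3r]$. Then
\[
\E_x[f(g(X_T));G]\ge f(r)+c\mu T-CMr^{-8\delta}.
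\]
\end{lemma}

\begin{proof}
Use the coupling of Proposition~\ref{prop:coupling}, and let $\sigma$ be as in Lemma~\ref{lem:bessel}. Let $G'$ be the event that \eqref{eq:coupling} holds, $\sigma>T$, and $X_T$ is regular. Since $r^2/T\asymp r^\delta$, its complement has probability at most $Cr^{-8\delta}$.

On $G'$ we have $|z(X_t)-Z_t|+y(X_t)\le Cr^{1-\eps}$ for $t\le T$. H\"older continuity and homogeneity of $g$ then give $|g(X_t)-g(Z_t)|\le Cr^{1-\eps\eta}$. So $G'\subseteq G$ for large $r$, and
\[
\bigl|\E_x[f(g(X_T));G]-\E f(g(Z_{T\wedge\sigma}))\bigr|\le CMr^{-8\delta}.
\]
Now apply Lemma~\ref{lem:bessel}.
\end{proof}

Let $\alpha':=\max(\alpha,-\delta)$, and for $r\ge1$ define
\[
f_\pm(r):=\int_1^ru^{\alpha'-1}(1\pm u^{-\delta})\ud u .
\]
Then $\cL f_-(u)\ge\delta u^{\alpha'-2-\delta}$. If $\alpha\ge0$, then also $\cL f_+(u)=-\delta u^{\alpha-2-\delta}$. For both functions we may take $M=Cr^{\alpha'+\delta}$. The function $u^2$ has $\cL u^2=2(2-\alpha)\ge2$. So, for regular $x$ with $r=g(x)$ large, Lemma~\ref{lem:step} gives
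\begin{align}
\E_x[f_-(g(X_T));G]&\ge f_-(r)+cr^{\alpha'-2\delta},\label{eq:sub}\\
\E_x[g(X_T)^2;G]&\ge r^2+cT,\label{eq:square}\\
\E_x[f_+(g(X_T));G]&\le f_+(r)-cr^{\alpha-2\delta}\qquad\text{if }\alpha\ge0 .\label{eq:super}
\end{align}

\begin{lemma}\label{lem:V}
If $\alpha\ge0$, there is a function $V$ with $V(x)\asymp\omega(|x|)$ for all states, and $V(x)=f_+(g(x))$ for regular states, such that
\begin{equation}\label{eq:V}
\E_xV(X_T)+\E_x[\omega(X^*);G^c]\le V(x)\quad\text{whenever $|x|$ is large}.
\end{equation}
\end{lemma}

\begin{proof}
The function $\omega$ is positive, increasing and concave, so $\omega(X^*)\le\omega(|x|)(1+X^*/|x|)$. By \eqref{eq:moment} and the Cauchy--Schwarz inequality, for any event $E$,
\begin{equation}\label{eq:cs}
\E_x[\omega(X^*);E]\le C\omega(|x|)\,\Pr_x(E)^{1/2}.
\end{equation}
On regular states, $c\,\omega(|x|)\le f_+(g(x))\le C_0\,\omega(|x|)$ for some $C_0$. On irregular states, put $V(x):=C_1\omega(|x|)$, with $C_1\ge C_0$ to be chosen.

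If $x$ is irregular, then \eqref{eq:irregular} and \eqref{eq:cs} bound the left side of \eqref{eq:V} by
\[
C(C_0+1)\,\omega(|x|)+CC_1|x|^{-4\delta}\omega(|x|),
\]
where $C$ does not depend on $C_1$. This is at most $V(x)$ if we take $C_1$ large and then $|x|$ large.

If $x$ is regular, the contribution of $G^c$ is at most $C(C_1+1)\omega(r)r^{-4\delta}=O(r^{\alpha-3\delta})$. It is absorbed by the negative term in \eqref{eq:super}.
\end{proof}

Fix $r_0\ge1$ so that those of \eqref{eq:sub}--\eqref{eq:V} that apply hold for $|x|>r_0$. Put $r_1:=\sup_{|z|\le r_0}g(z)$. Define the compressed chain by
\[
T_0:=0,\qquad\tX_n:=X_{T_n},\qquad T_{n+1}:=T_n+T(\tX_n),
\]
up to the index $\nu_0:=\inf\{n:|\tX_n|\le r_0\}$. Each step has duration at least $1$. Let $G_n$ and $X^*_n$ be the good event and the supremum for the step starting at $T_n$. Write $g_n:=g(\tX_n)$ and $\cG_n:=G_0\cap\dots\cap G_{n-1}$. For $b\le\infty$, let
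\begin{equation}\label{eq:nu}
\nu=\nu(b):=\nu_0\wedge\inf\{n:\cG_n\text{ fails or }g_n\ge b\}.
\end{equation}

\subsection{Transience}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Since $\alpha'<0$, the function $f_-$ increases to a finite limit $f_\infty$. Start from a regular $x$ with $r=g(x)>r_1$, and take $b=\infty$. By \eqref{eq:sub}, the process equal to $f_-(g_n)$ on $\cG_n$ and to $0$ otherwise, stopped at $\nu$, is a bounded submartingale. Its compensator is a.s.\ finite, so $\sum_{n<\nu}g_n^{\alpha'-2\delta}<\infty$. On $\{\nu=\infty\}$ this forces $g_n\to\infty$. All steps are then good, so $|z(X_t)|\to\infty$.

On $\{\nu<\infty\}$, the final value of the submartingale is at most $f_-(r_1)$. Hence
\[
\Pr_x(\nu<\infty)\le\frac{f_\infty-f_-(r)}{f_\infty-f_-(r_1)},
\]
which tends to $0$ as $r\to\infty$. From an arbitrary initial state, Lemma~\ref{lem:regular} shows that $X_t$ is regular with $g(X_t)\ge t^{1/4}$, with probability tending to $1$ as $t\to\infty$. The Markov property at time $t$ finishes the proof.
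\end{proof}

\subsection{Recurrence and upper bounds}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
By Lemma~\ref{lem:V},
\[
V(\tX_{n\wedge\nu_0})+\sum_{k<n\wedge\nu_0}\omega(X_k^*)\,1_{G_k^c}
\]
is a non-negative supermartingale. If $\sigma_b<T_{\nu_0}$, then $X_k^*\ge b$ for some $k<\nu_0$. Either $G_k$ fails, or $|\tX_k|\ge cb$. In both cases the supermartingale reaches $c\,\omega(b)$. The maximal inequality gives
\begin{equation}\label{eq:height}
\Pr_x(\sigma_b<T_{\nu_0})\le C\omega(|x|)/\omega(b).
\end{equation}
Since $\sigma_b<\infty$ a.s., letting $b\to\infty$ shows that $\nu_0<\infty$ a.s.

For $b=2^n$, split the path at the times $\sigma_{2^k}$. By \eqref{eq:exit}, \eqref{eq:height} and the bound $\omega(2^n)\le2^{n-k}\omega(2^k)$,
\[
\E_x[\sigma_b\wedge T_{\nu_0}]\le C\sum_{k=0}^n4^k\frac{\omega(|x|)}{\omega(2^k)}\le Cb^2\frac{\omega(|x|)}{\omega(b)}.
\]
Choose $b\asymp\sqrt t$ and use \eqref{eq:height} once more. For $t\ge1$ we get
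\begin{equation}\label{eq:truncated}
\E_x[T_{\nu_0}\wedge t]\le C\omega(|x|)\,t/\omega(\sqrt t).
\end{equation}

Next we claim that there are $t_1\ge1$ and $c_2>0$ with $\Pr_x(\tau\le t_1)\ge c_2$ whenever $|x|\le r_0$. To see this, suppress all external arrivals except the first of each stream. At most $r_0+K$ jobs are then ever present, and all have arrived by time $r_0$. Their total work has bounded mean, and some server is busy whenever the network is non-empty. So, for a suitable $t_1$, the modified network is empty at some time before $t_1$ with probability at least $1/2$. Independently of this, by (U), the following interarrival times all exceed $t_1$ with positive probability. In that case the two networks have the same queue lengths up to time $t_1$. This proves the claim.

Let $M_t:=\sup_{|x|\le r_0}\E_x[\tau\wedge t]\le t$. By \eqref{eq:truncated} and the strong Markov property, for all $x$,
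\begin{equation}\label{eq:Mt}
\E_x[\tau\wedge t]\le C\omega(|x|)\,t/\omega(\sqrt t)+M_t .
\end{equation}
For $|x|\le r_0$, apply \eqref{eq:Mt} at time $t_1$ and use \eqref{eq:moment}. This gives
\[
M_t\le t_1+Ct/\omega(\sqrt t)+(1-c_2)M_t,
\]
so $M_t\le Ct/\omega(\sqrt t)$. Now \eqref{eq:upper} follows from \eqref{eq:Mt} and Markov's inequality; it is trivial for $t<1$. In particular $\tau<\infty$ a.s.\ from every state, so the network is empty at arbitrarily large times.
\end{proof}

\subsection{Existence of the limits}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Let $U_-(x)$ and $U_+(x)$ be the lower and upper limits of $\omega(\sqrt t)\Pr_x(\tau>t)$. We first show that
\begin{equation}\label{eq:Uasymp}
U_\pm(x)=(c_*+o(1))\,\omega(g(x))\quad\text{as $|x|\to\infty$ through regular states}.
\end{equation}

\emph{Step 1: states at the diffusive scale.} Fix $\theta>0$. Let $t\to\infty$ along a sequence, and let $x_t$ be regular states with $z(x_t)/\sqrt t\to w\ne0$. By Proposition~\ref{prop:coupling} and (L), the path $(z(X_{st})/\sqrt t)_{s\le1}$ converges in law to $Z$ started at $w$, and $\sup_{s\le t}y(X_s)/\sqrt t\to0$ in probability. It follows that
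\begin{equation}\label{eq:diffusive}
\limsup\Pr_{x_t}(\tau>(1+\theta)t)\le\Pr_w(\tau_Z>1)\le\liminf\Pr_{x_t}(\tau>t).
\end{equation}
The second inequality holds because the paths bounded away from $0$ form an open set. The first is trivial if $\alpha=0$, when the middle term is $1$. Suppose $\alpha>0$. For each $\kappa>0$, the process $|X|$ falls below $\kappa\sqrt t$ by time $t$ with probability at least $\Pr_w(\tau_Z\le1)-o(1)$. By \eqref{eq:upper}, it then survives a further time $\theta t$ with probability at most $C\kappa^\alpha\theta^{-\alpha/2}+o(1)$. Letting $\kappa\to0$ gives the first inequality.

Here $\omega(g(x_t))/\omega(\sqrt t)\to g(w)^\alpha$. So \eqref{eq:diffusive}, Lemma~\ref{lem:survival} and compactness give a function $\Delta(u)$, tending to $0$ as $u\to0$, with the following property. For each $u\in(0,1)$ and all large $t$, every regular $x'$ with $u\sqrt t\le g(x')\le3u\sqrt t$ satisfies
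\begin{equation}\label{eq:window}
\begin{aligned}
\omega(\sqrt t)\,\Pr_{x'}(\tau>t)&\ge(c_*-\Delta(u))\,\omega(g(x')),\\
\omega(\sqrt t)\,\Pr_{x'}(\tau>(1+\theta)t)&\le(c_*+\Delta(u))\,\omega(g(x')).
\end{aligned}
\end{equation}

\emph{Step 2: reaching the diffusive scale.} Start from a regular $x$ with $r=g(x)>r_1$. Take $b\in(r,\infty)$ in \eqref{eq:nu}. Summing \eqref{eq:square} over the steps gives
\begin{equation}\label{eq:duration}
c\,\E_xT_{n\wedge\nu}\le\E_x[g_{n\wedge\nu}^2;\cG_{n\wedge\nu}]\le9b^2,
\end{equation}
so $\nu<\infty$ a.s. Let $\cS:=\cG_\nu\cap\{g_\nu\ge b\}$. On $\cS$, the state $\tX_\nu$ is regular, $b\le g_\nu\le3b$, and $\tau>T_\nu$. On $\cG_\nu\setminus\cS$ we have $g_\nu\le r_1$. Optional stopping in \eqref{eq:sub} and \eqref{eq:V} yields
\[
f_-(r)-f_-(r_1)\le\E_x[f_-(g_\nu);\cS]\le\E_x[f_+(g_\nu);\cS]\le f_+(r)-\E_x[V(\tX_\nu);\cS^c].
\]
Both $f_-$ and $f_+$ are asymptotic to the same multiple of $\omega$. Hence, as $r\to\infty$, uniformly in $b>r$,
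\begin{equation}\label{eq:weights}
\E_x[\omega(g_\nu);\cS]=(1+o(1))\,\omega(r),\qquad\E_x[\omega(|\tX_\nu|);\cS^c]=o(\omega(r)).
\end{equation}
Also $\Pr_x(\cS)\le C\omega(r)/\omega(b)$, so \eqref{eq:duration} gives $\E_xT_\nu\le Cb^2\omega(r)/\omega(b)$.

Now take $b=u\sqrt t$, and apply the strong Markov property at $T_\nu$. For large $t$, \eqref{eq:window} gives
\[
\omega(\sqrt t)\,\Pr_x(\tau>t)\ge(c_*-\Delta(u))\,\E_x[\omega(g_\nu);\cS].
\]
In the other direction, Markov's inequality gives $\omega(\sqrt t)\Pr_x(T_\nu>\theta t)\le Cu\,\omega(r)/\theta$. Using \eqref{eq:window} on $\cS$ and \eqref{eq:upper} on $\cS^c$, we obtain
\[
\omega(\sqrt t)\,\Pr_x(\tau>(1+2\theta)t)\le\frac{Cu}\theta\,\omega(r)+(c_*+\Delta(u))\,\E_x[\omega(g_\nu);\cS]+C\,\E_x[\omega(|\tX_\nu|);\cS^c].
\]
The upper limit of the left side is $(1+2\theta)^{-\alpha/2}U_+(x)$. Insert \eqref{eq:weights}, and let $t\to\infty$, then $u\to0$, then $\theta\to0$. This proves \eqref{eq:Uasymp}.

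\emph{Step 3: the two limits agree.} Put $D:=U_+-U_-$, so that $0\le D(x)\le C\omega(|x|)$. Apply the Markov property at a fixed time $s$, and then Fatou's lemma in both directions, with domination from \eqref{eq:upper} and \eqref{eq:moment}. This gives
\begin{equation}\label{eq:D}
D(x)\le\E_x[D(X_s);\tau>s].
\end{equation}
By \eqref{eq:Uasymp}, $D(x)=o(\omega(|x|))$ along regular states. Taking $s=T(x)$ in \eqref{eq:D}, and using Lemma~\ref{lem:regular} and \eqref{eq:cs}, extends this to all states. So for each $\kappa>0$ there is $C_\kappa$ with $D\le\kappa V+C_\kappa$.

Let $D_0:=\sup_{|x|\le r_0}D(x)<\infty$. Iterating \eqref{eq:D} along the compressed chain, and using Lemma~\ref{lem:V},
\[
D(x)\le\E_xD(\tX_{n\wedge\nu_0})\le D_0+\kappa V(x)+C_\kappa\Pr_x(\nu_0>n).
\]
Let $n\to\infty$ and then $\kappa\to0$, to get $D\le D_0$ everywhere. Then \eqref{eq:D} gives $D(x)\le D_0\Pr_x(\tau>s)$, which tends to $0$ as $s\to\infty$. So $U$ exists. The positivity statement follows from \eqref{eq:Uasymp}.
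\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iv)]
Under either assumption on the streams, every busy period starts from a state with the same law, and this law has finite mean. Let $X_0$ have this law. By (ii), (iii) and dominated convergence, $\omega(\sqrt t)\Pr(\mathcal B>t)\to\E U(X_0)<\infty$.

By \eqref{eq:Uasymp}, for large $r$ we have $U\ge1$ on the closed set of regular states with $g\ge r$. Let $\sigma$ be its hitting time. By Lemma~\ref{lem:regular}, the set is visited with positive probability, necessarily during some busy period. The busy periods have the same law, so $\Pr(\sigma<\tau)>0$. The strong Markov property at $\sigma$ and Fatou's lemma give $\E U(X_0)\ge\Pr(\sigma<\tau)>0$.
\end{proof}

\section{Examples and applications}\label{sec:examples}

\subsection{One or two critical stations}

If $d=1$, then $R$ is a positive number and (L) holds. If $d=2$, then (L) is equivalent to $\det A_0>0$. Indeed, solvability near a single face requires $R_{11}=A_{22}/\det A_0>0$. Conversely, if $\det A_0>0$, then $\beta_1,\beta_2\ge0$ and $\beta_1\beta_2<1$, so Theorem~\ref{thm:hr} applies.

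\begin{proof}[Proof of Proposition~\ref{prop:two}]
For $d=1$, take $g(z)=z$. For $d=2$, we use the harmonic functions of~\cite{vw}. The map $\Gamma^{-1/2}$ sends the quadrant to a wedge. The unit vectors $u_j$ along its sides are the images of $\sqrt{\Gamma_{jj}}\,e_j$, up to a common factor. Their inner product is $-\Gamma_{12}/\sqrt{\Gamma_{11}\Gamma_{22}}=\cos\theta_0$.

On the face $z_1=0$, the reflection direction $e_1-\beta_1e_2$ becomes a positive multiple of $u_1-\beta_1\sqrt{\Gamma_{11}/\Gamma_{22}}\,u_2$. Its angle to the inward normal, counted positively towards the vertex, has tangent
\[
\frac{\beta_1\sqrt{\Gamma_{11}/\Gamma_{22}}-\cos\theta_0}{\sin\theta_0}=\tan\theta_1 .
\]
Likewise, the angle on the face $z_2=0$ is $\theta_2$.

Take polar coordinates $(r,\vartheta)$ in the wedge, with $\vartheta=0$ along $u_1$, and put $\alpha:=(\theta_1+\theta_2)/\theta_0$. If $\alpha\ne0$, consider $r^\alpha\cos(\alpha\vartheta-\theta_2)$, which is positive away from the vertex. If $\alpha=0$, consider $\log r+\vartheta\tan\theta_2$. Each function is harmonic, and its gradient is orthogonal to the reflection direction on both faces. By It\^o's formula, it defines a function $g$ with properties (i)--(iii) of Proposition~\ref{prop:alpha}. The last paragraph of that proof identifies $\alpha$ with \eqref{eq:alpha}. Finally, $\theta_1+\theta_2$ has the sign of $\tan\theta_1+\tan\theta_2$.
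\end{proof}

\subsection{Generalized Jackson networks}\label{sec:gjn}

\begin{proof}[Proof of Corollary~\ref{cor:gjn}]
Identify classes with stations, and put $\tF:=I-\tP^\top$. The entry $(F^{-1})_{jk}$ is the mean number of visits to $j$ from $k$. Observing a route only at critical stations gives $A_0=\diag(m_1,\dots,m_d)\tF^{-1}$. Decomposing it at its first critical station gives the stated interpretation of $H$. Thus $R=\tF\diag(\gamma_1,\dots,\gamma_d)$, and (L) follows from Theorem~\ref{thm:hr}.

To check (S), let $F_\circ=I-P_\circ^\top$ be the block of $F$ indexed by the subcritical stations. For a fluid solution, put $w:=F_\circ^{-1}Q^\circ\ge0$. For $j\le d$, the function $N_j$ is non-decreasing. Also $F_\circ^{-1}\ge0$, and the off-diagonal entries of $F$ are non-positive. So \eqref{eq:balance} gives $w_k'\le N_k'$ a.e., for each $k>d$. When $Q_k>0$, we have $N_k'=\gamma_k-1/m_k<0$.

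Let $v:=F_\circ^{-1}\1$ and $M(t):=\max_{k>d}w_k(t)/v_k$. If $k$ attains the maximum, then
\[
Q_k=w_k-(P_\circ^\top w)_k\ge M\bigl(v_k-(P_\circ^\top v)_k\bigr)=M .
\]
Hence $M'\le-c$ at almost every time with $M>0$. This proves (S).

Using $\gamma=\lambda+P^\top\gamma$, rewrite \eqref{eq:Gamma} as
\[
\Sigma=F\diag(\gamma)+\diag(\gamma)F^\top+\sum_k\lambda_k(a_k-1)e_ke_k^\top+\sum_k\gamma_k(s_k-1)(Fe_k)(Fe_k)^\top .
\]
Since $HF=(\tF,0)$ and $H=(I,H^\circ)$, it follows that
\[
\Gamma=R+R^\top+\sum_k\lambda_k(a_k-1)(He_k)(He_k)^\top+\sum_{j\le d}\gamma_j(s_j-1)(\tF e_j)(\tF e_j)^\top .
\]
No subcritical service variance appears here.

For $d=2$, apply the linear functional $\Gamma\mapsto\beta_1\Gamma_{11}+2\Gamma_{12}+\beta_2\Gamma_{22}$ to each term. It vanishes on $R+R^\top$. On $(\tF e_j)(\tF e_j)^\top$ it equals $-\beta_j(1-\beta_1\beta_2)(1-\tP_{jj})^2$. So, by Proposition~\ref{prop:two}, $\alpha\ge0$ is equivalent to \eqref{eq:criterion}.
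\end{proof}

\begin{remark}
Suppose that $a_k=1$ for every stream and $s_j=1$ at every critical station. Then $(R,\Gamma)$ is the same as for the exponential network with the same means and routing. Combining Theorem~\ref{thm:main} with Popov's theorem~\cite{popov} shows that such a network is recurrent if and only if $d\le2$.
\end{remark}

\subsection{Acyclic priority networks}\label{sec:acyclic}

Call a network \emph{acyclic} if its classes can be ordered so that jobs move only to later classes, and every station gives priority to earlier classes. Feedforward networks with arbitrary priorities are acyclic, as are first-buffer-first-served re-entrant lines.

\begin{lemma}
An acyclic network satisfying \textup{(C)} also satisfies \textup{(S)} and \textup{(L)}.
\end{lemma}

\begin{proof}
For $j\le d$, class $j$ is the last class of its station in this order. So $A_{jk}=0$ if $k$ comes after $j$. After reordering, $A_0$ and $R$ are triangular with positive diagonal. The Skorokhod problem is then solved one coordinate at a time by the one-dimensional reflection map, which gives (L).

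Take a fluid solution with $|Q^\circ(0)|\le1$. We show, by induction along the order, that after a bounded time $B_k'=\gamma_km_k$ a.e., and that $Q_k=0$ if $k>d$. Once this holds for all earlier classes, class $k$ receives fluid at rate $\gamma_k$. At almost every time with $Q_k=0$ we have $Q_k'=0$, so $B_k'=\gamma_km_k$. When $Q_k>0$,
\[
B_k'=1-\sum_{l\succeq k,\ l\ne k}\gamma_lm_l .
\]
This equals $\gamma_km_k$ if $k\le d$, and is strictly larger if $k>d$. In the latter case $Q_k$, which has so far grown by a bounded amount, reaches $0$ in bounded time and stays there.
\end{proof}

\subsection{Queues in series}

\begin{proof}[Proof of Theorem~\ref{thm:series}]
Here $K=d$, $H=I$ and $R=F$, where $Fe_j=e_j-e_{j+1}$ for $j<d$ and $Fe_d=e_d$. Also $a>0$, since the interarrival times are unbounded, and
\[
\Gamma=ae_1e_1^\top+\sum_js_j(Fe_j)(Fe_j)^\top .
\]
For $d=2$ we have $\beta_1=1$, $\beta_2=0$, $\Gamma_{11}=a+s_1$, $\Gamma_{12}=-s_1$ and $\det\Gamma=\kappa^2>0$. Part (i) now follows from Theorem~\ref{thm:main} and Proposition~\ref{prop:two}. The first two stations of a longer series evolve autonomously, so (i) also gives the transience statement in (ii).

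For the recurrence statement, ($\Gamma$) holds by Remark~\ref{rem:hyp}. Multiplying $\Gamma$ by a constant only changes the speed of $Z$. So, to compute $\alpha$, we may take
\[
W=W^0e_1+\sum_j\sqrt{s_j/a}\,W^jFe_j,
\]
with independent standard Brownian motions $W^0,\dots,W^d$.

For $z\in\Sp$, let $Z^0$ solve the Skorokhod problem with input $z+W^0e_1$. Its pushing processes are $Y_1(t)=(-\inf_{s\le t}W^0_s-z_1)^+$ and $Y_j=(Y_{j-1}-z_j)^+$ for $j\ge2$. Hence $|Z^0|=1+W^0$ until this reaches zero, and $|Z^0|$ reaches $3$ before $1/3$ with probability $1/4$.

By (L), $Z-Z^0\to0$ as $\max_js_j/a\to0$, uniformly on bounded time intervals and in $z\in\Sp$. A Brownian motion crosses a level immediately after reaching it. So there is $c_d>0$ such that $\sup_{z\in\Sp}\pi_3(z)\le1/3$ whenever $\max_js_j\le c_d\,a$.

Observe $|Z|$ each time it has changed by a factor $3$. By scaling, it moves up with conditional probability at most $1/3$, so $2^{\log_3|Z|}$ is a supermartingale at these times. Therefore $\pi_{3^n}(z)\le2^{-n}$, and \eqref{eq:alpha} gives $\alpha\ge\log2/\log3>0$.
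\end{proof}

\appendix
\section{Quoted results}

The first result is due to Harrison \& Reiman~\cite{hr}; see~\cite[Ch.~7]{cy} for c\`adl\`ag inputs.

\begin{theorem}[Reflection map]\label{thm:hr}
Let $R=(I-\Pi^\top)\Delta$, where $\Pi$ is non-negative with spectral radius less than $1$ and $\Delta$ is diagonal with positive diagonal entries. Then the Skorokhod problem has a unique solution for every input. The solution is Lipschitz in the input for the uniform norm on $[0,T]$, with a constant independent of $T$.
\end{theorem}

The second combines the Krein--Rutman theorem~\cite[\S19]{deimling} with the perturbation theory of a simple isolated eigenvalue~\cite[Ch.~VII]{kato}.

\begin{theorem}[Principal eigenvalue]\label{thm:kr}
Let $\cK$ be a compact operator on $C(\Sp)$ that sends non-zero non-negative functions to strictly positive ones. Its spectral radius is a positive, algebraically simple eigenvalue with a strictly positive eigenfunction. For a family of such operators depending analytically on a real parameter, this eigenvalue is analytic in the parameter, and so is the eigenfunction when normalized at a point.
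\end{theorem}

The third is a weak form of Einmahl's estimate in the multidimensional invariance principle~\cite{einmahl}.

\begin{theorem}[Gaussian coupling]\label{thm:einmahl}
Let $S$ be a random walk in $\R^K$ whose increments are centred and have a finite moment of order $p>2$. There are $\eps'>0$ and $C<\infty$ such that, for each $n$, the walk can be coupled with a Brownian motion $W$ of the same covariance so that
\[
\Pr\Bigl(\max_{k\le n}|S(k)-W(k)|>n^{1/2-\eps'}\Bigr)\le Cn^{-\eps'} .
\]
\end{theorem}

\end{document}
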